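# Conformal boundary limit of $\Phi^4_2$ on the hyperbolic plane at weak coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the $\Phi^4_2$ measure on the hyperbolic plane at small coupling and show that its rescaled correlation functions converge as their arguments approach the circle at infinity. The limits are Möbius covariant, reflection positive and clustering. They are not Gaussian: the connected four-point function is given to leading order by the contact Witten diagram. This gives a non-perturbative construction of the Euclidean AdS/CFT boundary limit for an interacting bulk field. The main step is to show that the two-point function has an isolated simple pole, which we deduce from a bound on the linearised Langevin dynamic.

**Contents.** 1 Introduction · 2 Main technical results · 3 Bounds on the linearised equation · 4 The measure in infinite volume · A Local a priori bound · B Correlation inequalities

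## 1 Introduction

The basic example of an interacting field in two-dimensional Euclidean anti-de Sitter space is the $\Phi^4$ theory on the hyperbolic plane $\mathbf H$, with formal action
$$\int_{\mathbf H}\Big(\frac12|\nabla\phi|^2+\frac{m^2}2\phi^2+\frac\lambda4\phi^4\Big)\,dx .$$
We realise $\mathbf H$ as the unit disc, with origin $o$ and metric $\ell(x)^{-2}|dx|^2$, where $\ell(x)=(1-|x|^2)/2$. Integrals are taken with respect to Riemannian area. The distance is given by
$$\cosh d(x,y)=1+\frac{|x-y|^2}{2\ell(x)\ell(y)} .\tag{1.1}$$
We fix $m>0$ and set $\nu=(m^2+\frac14)^{1/2}$ and $s_0=\nu+\frac12$. The kernel $G_s$ of $(-\Delta+s(s-1))^{-1}$ satisfies
$$G_s(x,y)\sim C_s e^{-s\,d(x,y)}\quad\text{as }d(x,y)\to\infty,\qquad C_s=\frac{\Gamma(s)}{2\sqrt\pi\,\Gamma(s+\frac12)} .\tag{1.2}$$
At $\lambda=0$ the field is Gaussian with covariance $G_{s_0}$. The correlations of $\ell(x)^{-s_0}\phi(x)$ therefore converge on the unit circle to those of a generalised free field of dimension $s_0$.

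The AdS/CFT correspondence [Mal98, GKP98, Wit98], in the form given in [BDHM98], predicts that such limits also exist for $\lambda>0$, with a corrected exponent, and that they define a non-Gaussian conformal theory. To our knowledge, this has not been established beyond perturbation theory for any polynomial interaction. A mass gap does not suffice. The limit is finite and non-zero only if the two-point function is asymptotic to a pure exponential, whose rate is not known in advance.

We approximate $\mathbf H$ by closed surfaces. Let $M$ be a closed Riemannian surface with a smooth positive function $m_M$, and set $A=-\Delta+m_M^2$. Let $\phi_\varepsilon$ be the average of $\phi$ against a fixed mollifier depending on geodesic distance at scale $\varepsilon$. Let $c_\varepsilon$ be the variance of $\phi_\varepsilon(x)$ for the free field on $\mathbf H$. On every surface, $:\!\phi^k\!:$ denotes the limit of the $k$th Hermite polynomial of $\phi_\varepsilon$ with variance parameter $c_\varepsilon$, so that the renormalisation is local. We set
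$$\mu_M(d\phi)\propto\exp\Big(-\frac\lambda4\int_M:\!\phi^4\!:\Big)\,\mathcal N(0,A^{-1})(d\phi).$$
We say that $M$ *contains* $B(o,r)$ if it is equipped with an isometric embedding of this ball of $\mathbf H$, on which $m_M=m$.

Our first result identifies the theory in the bulk.

**Theorem 1.1.** *There is $\lambda_\star>0$ such that, for $\lambda\in(0,\lambda_\star]$, there is a probability measure $\mu$ on $\mathcal D'(\mathbf H)$ with the following property. Whenever $M_n$ contains $B(o,r_n)$ and $r_n\to\infty$, the finite-dimensional distributions and moments of $\mu_{M_n}$ converge to those of $\mu$. The measure $\mu$ is invariant under all isometries of $\mathbf H$ and is reflection positive across every geodesic.*

Our main result concerns the boundary. A *bump* is a non-zero, non-negative, smooth radial function $\chi$ supported in $B(o,1)$, and $\chi_x$ is its translate to $x$. For $|\xi|=1$ we write $p_\xi(y)=\ell(y)/|\xi-y|^2$.

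**Theorem 1.2.** *If $\lambda_\star$ is small enough, then for $\lambda\in(0,\lambda_\star]$ there are $s>1$ and $Z>0$, with $(s,Z)\to(s_0,1)$ as $\lambda\to0$, such that the following holds. For every bump there is $c_\chi>0$ such that, with $\mathcal O(x)=c_\chi\ell(x)^{-s}\phi(\chi_x)$, the limits*
$$\mathcal G_n(\xi_1,\dots,\xi_n)=\lim_{x_i\to\xi_i}\mu\big(\mathcal O(x_1)\cdots\mathcal O(x_n)\big)$$
*exist for all distinct points of the unit circle and do not depend on $\chi$. They are continuous and symmetric, they vanish for odd $n$, and $\mathcal G_2(\xi_1,\xi_2)=|\xi_1-\xi_2|^{-2s}$. Furthermore:*

1. *(Conformal covariance.) For every isometry $\gamma$ of $\mathbf H$, one has $\mathcal G_n(\gamma\xi)\prod_i|\gamma'(\xi_i)|^s=\mathcal G_n(\xi)$.*
2. *(Reflection positivity.) Let $\theta$ be the reflection in a diameter, and let $\xi^{(1)},\dots,\xi^{(k)}$ be tuples of distinct points in one of the two open half-circles. Then the matrix $\big(\mathcal G(\theta\xi^{(i)},\xi^{(j)})\big)_{ij}$ is positive semidefinite.*
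3. *(Bounds and clustering.) One has $0\le\mathcal G_n\le\sum_{\text{pairings}}\prod\mathcal G_2$. Suppose that $\gamma_k$ are isometries such that, for all $j$, $|\gamma_k'(\eta_j)|\to0$ and $\gamma_k\eta_j$ converges to a point outside $\{\xi_1,\dots,\xi_n\}$. Then*
$$\mathcal G_{n+l}(\xi,\gamma_k\eta)\prod_j|\gamma_k'(\eta_j)|^s\to\mathcal G_n(\xi)\,\mathcal G_l(\eta).$$
4. *(Interaction.) The connected four-point function $\mathcal G_4^c$ is not identically zero. With $C(\xi)$ independent of $\lambda$, it satisfies*
$$0\le\mathcal G^c_4(\xi)+6\lambda(ZC_s)^2\int_{\mathbf H}\prod_{i=1}^4p_{\xi_i}(y)^s\,dy\le C(\xi)\lambda^2 .\tag{1.3}$$

**Remark 1.3.** The integral in (1.3) is the contact Witten diagram. The resulting negative sign of $\mathcal G_4^c$ shows that the boundary field is not a Wick power of a generalised free field either, since those have non-negative connected functions.

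**Remark 1.4.** Since $s>1$, the function $\mathcal G_2$ is not locally integrable, so the result concerns correlations at separated points. We do not show that the whole spectrum of boundary dimensions is discrete. We also do not treat strong coupling or the three-dimensional bulk.

### 1.1 Brief review of the literature

Field theory on hyperbolic space was advocated in [CW90]. Its boundary correlations are a standard source of solutions to the conformal bootstrap, see [HPPS09, PPT+17]. On the rigorous side, [BBMS00] derives a conformal theory from a bulk theory under the assumption that the boundary limits exist, and [DR02] compares the two usual prescriptions for the boundary field.

The closest constructive work is that of Gottschalk and Thaler. In [GT08] they define the boundary generating functional with a volume cutoff on the interaction, so that conformal invariance depends on the removal of this cutoff. They then show that the limit of this functional is trivial for an ultraviolet regularised $\Phi^4$ interaction [GT09] and for exponential interactions on $\mathbf H$ [GT13]. There is no conflict with Theorem 1.2: we remove the cutoff first, use the exponent of the interacting theory, and keep the boundary points apart.

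Stochastic quantisation has been used on the sphere in [DDJ25]. Invariant measures on a class of metric measure spaces are constructed, without uniqueness, in [CY26].

Our starting point is the work of Duch, Hairer, Yi and Zhao [DHYZ25] on $\Phi^4_3$ in $\mathbf R^3$. They bound the linearised dynamic uniformly in the volume and the initial condition. Their proof combines coming down from infinity [MW20], the time-dependent weights of [HL15], the stopping times of [KT25], a Feynman–Kac comparison, and an average over the centre of the weight. Section 3 follows this scheme. They use the bound to obtain uniqueness and decay of correlations. The main new observation here is that a refinement of it also isolates the one-particle pole.

In flat space, the one-particle structure of weakly coupled models was obtained by cluster expansion in [GJS74]. Our route is closer to the analysis of lattice spin systems through the Witten Laplacian on one-forms [HS94, Sjö96], from which we borrow the idea of a Schur complement with respect to the constant forms. The passage from two to $n$ points uses classical correlation inequalities [New75, BFS83].

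### 1.2 Role of the geometry

Negative curvature affects the argument in two ways. First, balls of radius $r$ have area of order $e^r$. The noise therefore reaches size $r^{1/2}$ in such a ball, and our bound on the potential of the linearised equation grows faster than $r$. This forces us to use superexponential weights, which lose a constant factor per unit time. We recover the sharp rate by comparison with the free semigroup.

Second, the spectrum of $-\Delta$ starts at $\frac14$. The free decay $e^{-s_0d}$ then corresponds to the weight $e^{\nu d}$ in $L^2$. To see past the pole we need weights $e^{ad}$ with $a>\nu$, for which the linearised flow grows. We show that its *fluctuating* part still contracts.

## 2 Main technical results

We first recall the dynamic on a closed surface. We then state our bounds on the linearised equation and on the two-point function, which are proved in Sections 3 and 4, and deduce Theorem 1.2 from them.

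We fix $\kappa=\frac1{100}$ and $a_0\in(\frac12,\nu)$. A *weight of slope $a$* is a positive function $w$ such that $\log w$ is $a$-Lipschitz. We write $\|f\|$ for the $L^2$ norm and $\|f\|_w=\|wf\|$.

Let $W$ be a cylindrical Wiener process on $L^2(M)$ with respect to a filtration $(\mathcal F_t)$ satisfying the usual conditions. For smooth $h$, consider
$$d\Phi=(-A\Phi-\lambda:\!\Phi^3\!:+h)\,dt+\sqrt2\,dW .\tag{2.1}$$
Set $X_\sigma(t)=\sqrt2\int_\sigma^te^{-(t-r)A}dW_r$. Equation (2.1) means that $v=\Phi-X_\sigma$ solves
$$(\partial_t+A)v=-\lambda\big(v^3+3X_\sigma v^2+3:\!X_\sigma^2\!:v+:\!X_\sigma^3\!:\big)+h\tag{2.2}$$
for $t>\sigma$. By the binomial identity for Hermite polynomials, the equations for different $\sigma$ are consistent.

**Proposition 2.1.** *For every initial condition in $\mathcal C^{-\kappa}(M)$, equation (2.1) has a unique global solution such that $v=\Phi-X_0\in C((0,\infty),C^1)$ and $\|v(t)\|_{\mathcal C^{2\kappa}}=O(t^{-2\kappa})$ as $t\to0$. It depends continuously on $h$. The measure $\mu_M^h\propto e^{\phi(h)}\mu_M$ is reversible for it.*

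*Proof.* This is the theory of Da Prato and Debussche [DPD03]; see [TW18] for this choice of spaces. The fixed point argument uses only the product rule and heat smoothing in Hölder spaces, and both hold on a closed surface. Lemma 3.2 below excludes blow-up.

For reversibility, insert a smooth spectral cutoff of $A$ in the interaction. The resulting gradient dynamic is the product of a finite-dimensional reversible diffusion and an Ornstein–Uhlenbeck process. The Wick powers and Gibbs densities converge as the cutoff is removed (see [ORT23] for closed surfaces). The solutions then converge by continuity of the fixed point, and reversibility passes to the limit. ∎

Uniform estimates will be proved on one particular family of surfaces.

**Definition 2.2.** Let $\psi$ be smooth and non-increasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Equip the plane with the metric $dr^2+f(r)^2d\alpha^2$, where
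$$f(0)=0,\qquad f'(r)=1+\psi(r-R)(\cosh r-1).$$
It is hyperbolic for $r\le R$, and the region $r\ge R+1$ is the exterior of a Euclidean disc of radius $f(R+1)$. Let $M_R$ be the torus obtained from the concentric square of side $4f(R+1)$, with $m_{M_R}^2=\nu^2-\frac14\psi(r-\frac R2+1)$.

The surface $M_R$ contains $B(o,\frac R2-1)$. A change of radial variable shows that it is conformal to a flat square torus. Its curvature, the derivatives of its curvature and its inverse injectivity radius are bounded uniformly in $R$. Since $f''\le\psi(r-R)\sinh r\le f$, the curvature is at least $-1$, so balls of radius $r$ have area $O(e^r)$.

On $\mathbf H$ we have $-\Delta\ge\frac14$. The IMS localisation formula, with a partition of unity varying on $\frac R2\le r\le R$, therefore gives $A\ge\nu_R^2:=\nu^2-CR^{-2}$. The identity $\langle w^2f,Af\rangle=\langle wf,Awf\rangle-\|f\nabla w\|^2$ then shows that, for weights of slope $a$,
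$$\|e^{-tA}f\|_w\le e^{(a^2-\nu_R^2)t}\|f\|_w .\tag{2.3}$$

From now on $M=M_R$ with $R$ large, and $\lambda$ is small. Both thresholds depend only on $m$. Implicit constants are independent of $R$ and $\lambda$.

### 2.1 Linearised equation

**Definition 2.3.** Let $O\subset M$ be open. Let $\Phi,\Phi'$ be adapted solutions of (2.1) in $O$, with drifts $|h|,|h'|\le1$, which locally have the regularity stated in Proposition 2.1. Let $\vartheta:M\to[0,1]$ be $1$-Lipschitz and supported at distance at least $4$ from $M\setminus O$. With $v=\Phi-X_\sigma$ and $v'=\Phi'-X_\sigma$, set
$$V=U_\sigma+\lambda\vartheta\,(v^2+vv'+v'^2),\qquad U_\sigma=3\lambda\vartheta\,\big(:\!X_\sigma^2\!:+X_\sigma(v+v')\big).\tag{2.4}$$
We call such a $V$ *admissible*, and denote by $J(\sigma,t)$ the propagator on $L^2(M)$ of $(\partial_t+A+V)D=0$.

The potential $V$ does not depend on $\sigma$, since it is the limit of $\lambda\vartheta(\Phi_\varepsilon^2+\Phi_\varepsilon\Phi'_\varepsilon+\Phi_\varepsilon'^2-3c_\varepsilon)$. Where $\vartheta=1$, we have $\lambda(:\!\Phi^3\!:-:\!\Phi'^3\!:)=V(\Phi-\Phi')$.

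In the *stationary case* we take $O=M$, $\vartheta=1$ and $h=h'=0$, and $\Phi=\Phi'$ is the stationary solution with law $\mu_M$, defined for all $t\in\mathbf R$.

**Theorem 2.4.** *There is $\delta_\lambda$, tending to $0$ with $\lambda$, such that the following holds for all weights of slope $\nu+1$ and all $0\le\sigma\le t\le\sigma+1$.*

(a) *For every admissible potential there is a random operator $\tilde J(\sigma,t)$ such that $J$ and $\tilde J-J$ preserve positivity and, for all $\mathcal F_\sigma$-measurable $F$,*
$$\mathbb E\|(\tilde J(\sigma,t)-e^{-(t-\sigma)A})F\|_w^2\le\delta_\lambda^2\,\mathbb E\|F\|_w^2 .$$

(b) *In the stationary case, for all deterministic $f$,*
$$\mathbb E\|(J(\sigma,t)-e^{-(t-\sigma)A})f\|_w^2\le\delta_\lambda^2\|f\|_w^2 .$$

**Remark 2.5.** Since $|JF|\le\tilde J|F|$, we can iterate (a) and use (2.3). For weights of slope $a_0$, all $t\ge\sigma$ and all $\mathcal F_\sigma$-measurable $F$, this gives
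$$\mathbb E\|J(\sigma,t)F\|_w^2\lesssim e^{-c(t-\sigma)}\,\mathbb E\|F\|_w^2\tag{2.5}$$
with $c>0$. When $w=1$ we may take $c=\nu^2$.

One cannot take $\tilde J=J$ in (a), because a large initial condition makes $J$ much smaller than the free semigroup. The one-sided comparison will be enough. The reason is that $J$ is the average of $\tilde J$ and of $2J-\tilde J$, and the latter is again dominated by $\tilde J$.

### 2.2 Two-point function

Let $S$ denote the covariance operator of $\mu$, as well as its kernel.

**Theorem 2.6.** *There are $\eta_0>0$, depending only on $m$, and $s=s_0+O(\delta_\lambda)$ and $Z=1+O(\delta_\lambda)$, such that for every bump*
$$|(S\chi_x)(y)-Z(G_s\chi_x)(y)|\lesssim e^{-(s+\eta_0)d(x,y)}$$
*uniformly over $x,y\in\mathbf H$.*

We also need the following consequences of classical inequalities, proved in Appendix B. Given non-negative test functions $f_i$ and a finite set $I$ of indices, write $\langle I\rangle=\mu(\prod_{i\in I}\phi(f_i))$.

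**Proposition 2.7.** *The measure $\mu$ is reflection positive, and $\int S(o,y)^2dy\lesssim1$. Furthermore,*
$$0\le\langle I\rangle\le\sum_{\text{pairings of }I}\ \prod_{\{i,j\}}\langle f_i,Sf_j\rangle .\tag{2.6}$$
*For disjoint $I,I'$ of even size,*
$$0\le\langle I\cup I'\rangle-\langle I\rangle\langle I'\rangle\le\sum\langle I_1\cup I_1'\rangle\langle I_2\cup I_2'\rangle,\tag{2.7}$$
*where the sum runs over partitions $I=I_1\sqcup I_2$ and $I'=I_1'\sqcup I_2'$ into sets of odd size. Finally, let $u_4$ be the joint cumulant of $\phi(f_1),\dots,\phi(f_4)$ and set $L_i=Sf_i$. Then*
$$0\le u_4+6\lambda\int L_1L_2L_3L_4\le18\lambda^2\sum_{\{ij\}\{kl\}}\iint (L_iL_j)(y)\,S(y,y')^2\,(L_kL_l)(y')\,dy\,dy',\tag{2.8}$$
*where the sum runs over the three pairings of $\{1,2,3,4\}$.*

### 2.3 Application to the boundary limit

*Proof of Theorem 1.2.* Let $\hat\chi>0$ be the integral of $\chi$ against the radial solution of $\Delta\varphi=s(s-1)\varphi$ with $\varphi(o)=1$. The mean value property gives $(G_s\chi_x)(y)=\hat\chi\,G_s(x,y)$ for $d(x,y)>1$. Set $c_\chi=(ZC_s)^{-1/2}\hat\chi^{-1}$. By Theorem 2.6, (1.1) and (1.2),
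$$\mu(\mathcal O(x)\mathcal O(x'))\to|\xi-\xi'|^{-2s}\qquad\text{as }(x,x')\to(\xi,\xi'),\ \xi\ne\xi' .\tag{2.9}$$
This remains true if the two factors use different bumps.

*(A) Existence of the limit.* Choose a geodesic separating $\xi_1$ from $\xi_2,\dots,\xi_n$, and let $\theta$ be the reflection in it. Take $x_1,x_1'$ near $\xi_1$ and $x_i$ near $\xi_i$. Set
$$E=\mathcal O(x_1)-\mathcal O(x_1'),\qquad F=\prod_{i\ge2}\mathcal O(x_i).$$
These are supported on opposite sides of the geodesic, so reflection positivity gives
$$\mu(EF)^2\le\mu(E\,\theta E)\,\mu(F\,\theta F).$$

For every isometry $\gamma$ we have $\ell(\gamma x)=|\gamma'(x)|\ell(x)$. Hence $\theta\mathcal O(x)=|\theta'(x)|^s\mathcal O(\theta x)$. By (2.9), the four terms in $\mu(E\,\theta E)$ cancel in the limit. By (2.6) and (2.9), $\mu(F\,\theta F)$ stays bounded.

Changing one variable at a time shows that the limit exists and does not depend on the bump. It is continuous because it is a joint limit. Symmetry, the vanishing for odd $n$, properties 1 and 2, and the bound in property 3 are inherited from $\mu$.

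*(B) Clustering.* The quantity $|\gamma'(\eta_i)\gamma'(\eta_j)|^s\,\mathcal G_2(\gamma\eta_i,\gamma\eta_j)$ does not depend on $\gamma$, while $|\gamma_k'(\eta_j)|^s\,\mathcal G_2(\xi_i,\gamma_k\eta_j)\to0$. If $n$ and $l$ are odd, every pairing contains a mixed pair, so the limit is zero as claimed. If both are even, (2.7) reduces the claim to the odd case. In the remaining case both sides vanish.

*(C) The four-point function.* Let $x_i\to\xi_i$ along radii, and write $p_i=p_{\xi_i}$. We have
$$|x_i-y|^2+4\ell(x_i)\ell(y)=|1-\bar x_iy|^2\ge\tfrac14|\xi_i-y|^2,$$
so (1.1) gives $e^{-d(x_i,y)}\lesssim\ell(x_i)p_i(y)$. By Theorem 2.6, the functions $c_\chi\ell(x_i)^{-s}S\chi_{x_i}$ are thus bounded by a multiple of $p_i^s$. They converge pointwise to $(ZC_s)^{1/2}p_i^s$.

In the rest of the proof, constants may depend on $\xi$. For $i\neq j$ the product $p_ip_j$ is bounded. Since $s>1$, it follows that
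$$(p_ip_j)^s\lesssim p_ip_j,\qquad (p_kp_l)^s\lesssim(p_kp_l)^{1/2}\le p_k+p_l .$$
For distinct $i,j,k$, the function $p_ip_jp_k$ is integrable on $\mathbf H$, because its density with respect to Euclidean area is $O(|\xi_i-y|^{-1})$ near $\xi_i$. Dominated convergence therefore applies to the single integral in (2.8).

For the double integral, note that $p_k$ is harmonic and $S$ is radial. Consequently,
$$\int S(y,y')^2(p_k+p_l)(y')\,dy'=(p_k+p_l)(y)\int S(o,y')^2dy'\lesssim(p_k+p_l)(y).$$
The normalised right-hand side of (2.8) is thus $O(\lambda^2)$, which proves (1.3).

For a fixed quadruple, the integral in (1.3) has a positive limit as $\lambda\to0$. Hence $\mathcal G_4^c(1,i,-1,-i)<0$ for all small $\lambda>0$. ∎

## 3 Bounds on the linearised equation

In this section we prove Theorem 2.4. Section 3.1 collects local bounds on the noise and on the solution. Section 3.2 deduces the theorem from a deterministic estimate, which is proved in Section 3.3.

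### 3.1 Local norms and stochastic objects

For a distribution $Y$ on $M$, let $\|Y\|_x$ be the supremum of $r^\kappa|Y(g)|$. Here $r\in(0,1]$, and $g$ is supported in a ball of radius $r$ inside $B(x,2)$, with $|g|\le r^{-2}$ and $|\nabla g|\le r^{-3}$. This is a local $\mathcal C^{-\kappa}$ norm.

We use two standard facts, which transfer from the plane [MW17] through normal coordinates. Multiplication is bounded from $\mathcal C^{-\kappa}\times\mathcal C^{2\kappa}$ to $\mathcal C^{-\kappa}$. Moreover, for $g$ supported in $B(x,1)$,
$$|Y(g)|\lesssim\|Y\|_x\,\|g\|_{L^1}^{1-\kappa}\,\|g\|_{W^{1,1}}^\kappa .\tag{3.1}$$

Fix a maximal $\frac12$-separated set $\Lambda\subset M$. A ball of radius $r$ contains $O(e^r)$ of its points. Fix also a partition of $M$ into cells $C_z\subset B(z,1)$, $z\in\Lambda$, and a uniformly smooth partition of unity subordinate to these balls. We write $X=X_{-\infty}$.

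**Lemma 3.1.** *For $k\in\{1,2,3\}$, uniformly over $x$, $\sigma$ and $y\ge1$,*
$$\mathbb P\Big(\sup_{\sigma<t\le\sigma+1}(t-\sigma)^\kappa\|:\!X_\sigma^k\!:(t)\|_x>y^k\Big)\lesssim e^{-cy^2}.$$
*The same holds for $X$ without the factor $(t-\sigma)^\kappa$.*

*Proof.* The covariance of $X_\sigma$ between times $t$ and $t'$ is $\int_{|t-t'|}^{t+t'-2\sigma}e^{-rA}dr$. By bounded geometry, the heat kernel has the same short-time bounds and leading asymptotics as in the plane, uniformly in $R$. For large $r$ it is $O(e^{-m^2r})$.

The second moment estimates and Kolmogorov argument of [MW17, Section 5] therefore bound the centred Wick powers, uniformly in $x$ and $R$. Our Wick powers are combinations of these, because $\mathbb E X_{\sigma,\varepsilon}(t,x)^2-c_\varepsilon$ converges to a function which is $O(1+|\log(t-\sigma)|)$. For $X$, this function is $O(1)$. The tail bound follows from hypercontractivity in the Wiener chaos of order at most $k$. ∎

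The next lemma expresses the coming down from infinity property. It is proved in Appendix A.

**Lemma 3.2.** *Let $r\in(0,1]$. Suppose that $u$ and $\nabla u$ are continuous on $[t-r^2,t]\times\bar B(x,r)$, and that in this cylinder*
$$(\partial_t-\Delta)u=-u^3+Y_1u^2+Y_2u+Y_3,\qquad\sup_{t'\in[t-r^2,t]}\|Y_k(t')\|_x\le r^{\kappa-k}.$$
*Then $|u(t,x)|+|\nabla u(t,x)|^{1/2}\lesssim r^{-1}$.*

By (2.2), the lemma applies to $u=\lambda^{1/2}(\Phi-X_\sigma)$ with
$$Y_1=-3\lambda^{1/2}X_\sigma,\qquad Y_2=-3\lambda:\!X_\sigma^2\!:-m_M^2,\qquad Y_3=-\lambda^{3/2}:\!X_\sigma^3\!:+\lambda^{1/2}h .$$
Together with Lemma 3.1, it shows that every solution in $O$ satisfies
$$\mathbb E\|(\Phi-X_{t-1})(t)\|^p_{C^1(B(x,2))}\lesssim_p\lambda^{-p/2}\tag{3.2}$$
for $t\ge1$ and $B(x,4)\subset O$. In the stationary case the same holds for $\Phi-X$, with a supremum over $t\in[0,1]$ inside the expectation. We also need a bound which is uniform in $\lambda$.

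**Lemma 3.3.** *In the stationary case, $v=\Phi-X$ satisfies $\mathbb E\sup_{[0,1]\times B(x,1)}v^2\lesssim1$.*

*Proof.* Let $w=e^{-a_0d(\cdot,x)}$ and test (2.2) against $w^2v$. Since $a_0<\nu_R$, we have $\langle w^2v,Av\rangle\gtrsim\|wv\|_{H^1}^2$. Set
$$E_z=1+\|v\|_{L^4(B(z,1))}^4+\|v\|_{H^1(B(z,1))}^2 .$$
For $1\le j\le3$, the $L^1$ norm of $v^j$ on $B(z,1)$ is $O(E_z^{3/4})$ and its $W^{1,1}$ norm is $O(E_z)$. By (3.1), the terms containing $X$ are therefore bounded by
$$C\lambda\sum_{z\in\Lambda}w(z)^2E_z^{4/5}\sum_k\|:\!X^k\!:\|_z .$$
We use Young's inequality to absorb $E_z$ into the quadratic and quartic terms. This gives
$$\frac d{dt}\|v\|_w^2\le-c\|v\|_w^2+C\lambda\sum_{z\in\Lambda}w(z)^2\Big(1+\sum_k\|:\!X^k\!:\|_z\Big)^5 .$$

As $2a_0>1$, the last sum has bounded expectation. Stationarity gives $\mathbb E\|v(0)\|_w^2\lesssim\lambda$, and integration in time then gives $\mathbb E\sup_{[0,1]}\|v\|_w^2\lesssim\lambda$. We conclude using (3.2) and the two-dimensional inequality
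$$\|v\|_{L^\infty(B(x,1))}^2\lesssim\|v\|_{L^2(B(x,2))}\|v\|_{C^1(B(x,2))}.\qquad∎$$

### 3.2 Proof of Theorem 2.4

Given a centre $z\in\Lambda$, set
$$\rho(x)=1+d(x,z),\qquad\omega_t=\exp\big(-(1+t)\rho^{3/2}\big).$$
Write $J_U$ for the propagator of $\partial_t+A+U$.

**Proposition 3.4.** *There are $\bar\delta>0$ and $C_0\ge1$ with the following property. Let $0\le\sigma<T\le1$ and $\delta\le\bar\delta$, and suppose that*
$$\|U(t)\|_x\le\delta\big((t-\sigma)^{-9/10}+\rho(x)^{4/3}\big)\qquad\text{for all }t\in(\sigma,T),\ x\in M.\tag{3.3}$$
*Then, for $t\in[\sigma,T]$,*
$$\|\omega_tJ_U(\sigma,t)F\|\le C_0\|\omega_\sigma F\|,\qquad\|\omega_t(J_U(\sigma,t)-e^{-(t-\sigma)A})F\|\le C_0\delta\|\omega_\sigma F\| .$$

*Proof of Theorem 2.4.* After a shift in time, it suffices to consider $J(0,t)$ with $t\le1$. Fix a centre $z$.

*(A) Stopping times.* For a stopping time $\sigma$, let $T(\sigma)$ be the minimum of $\sigma+1$ and the infimum of the times $t>\sigma$ at which the bound
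$$\|:\!X_\sigma^k\!:(t)\|_x\le\lambda^{-k/4}(t-\sigma)^{-\kappa}\rho(x)^{k/2}\qquad\text{for all }x\in M,\ k\le3\tag{3.4}$$
fails. The variable $T(\sigma)-\sigma$ depends only on the increments of $W$ after $\sigma$, so it is independent of $\mathcal F_\sigma$. By Lemma 3.1, for small $\lambda$,
$$\mathbb P(T(\sigma)<\sigma+1)\le C\sum_{x\in\Lambda}e^{-c\lambda^{-1/2}\rho(x)}\le\lambda .$$
Set $T_0=0$, $T_{i+1}=T(T_i)$ and $N_z=\min\{i:T_i\ge1\}$. Then $N_z$ is independent of $\mathcal F_0$, and $\mathbb P(N_z>i)\le\lambda^i$.

*(B) The potential between stopping times.* Let $\sigma<t<T(\sigma)$. Choose
$$r^{-1}=C\big((t-\sigma)^{-1/2}+\rho(x)^{0.52}\big)$$
with $C$ large. Then $(t-\sigma)^{-\kappa}\le r^{-2\kappa}$, and $0.52(k-3\kappa)\ge k/2$. Hence (3.4) implies the hypothesis of Lemma 3.2 for both $\lambda^{1/2}v$ and $\lambda^{1/2}v'$ near the support of $\vartheta$.

By interpolation, their local $\mathcal C^{2\kappa}$ norms are $O(r^{-1-2\kappa})$. It follows that
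$$\|U_\sigma(t)\|_x\lesssim\lambda^{1/4}\rho^{1/2}r^{-1-4\kappa}\lesssim\lambda^{1/4}\big(\rho^{1/2}(t-\sigma)^{-0.52}+\rho^{1.05}\big).$$
Young's inequality with exponents $\frac83$ and $\frac85$ yields (3.3) with $\delta=C\lambda^{1/4}$. This bound does not involve the values of $\Phi$ and $\Phi'$ at time $\sigma$.

*(C) Comparison.* By (2.4), $V-U_\sigma$ is a non-negative function. The Feynman–Kac formula, applied to mollified potentials before passing to the limit, shows that $J(\sigma,t)$ and $J_{U_\sigma}(\sigma,t)-J(\sigma,t)$ preserve positivity. Applying Proposition 3.4 on each interval $[T_i,T_{i+1}\wedge1]$ gives
$$\|\omega_tJ(0,t)F\|\le C_0^{N_z}\|\omega_0F\| .\tag{3.5}$$

On the cell $C_z$, define $\tilde J(0,t)F$ to be $J_{U_0}(0,t)F$ if $N_z=1$, and $J(0,t)F$ otherwise. Then $\tilde J-J$ preserves positivity. Since $\omega_t\gtrsim1$ on $C_z$,
$$\|\mathbf 1_{C_z}(\tilde J(0,t)-e^{-tA})F\|\lesssim\big(\lambda^{1/4}+C_0^{N_z}\mathbf 1_{N_z>1}\big)\|\omega_0F\| .$$
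The prefactor is independent of $\mathcal F_0$, and its second moment is $O(\lambda^{1/2})$.

*(D) Averaging over the centre.* Square the last bound, take expectations, multiply by $w(z)^2$ and sum over $z$. The superexponential decay of $\omega_0$ gives
$$\sum_{z\in\Lambda}w(z)^2e^{-2(1+d(x,z))^{3/2}}\lesssim w(x)^2 .$$
This proves (a).

*(E) The stationary case.* Decompose $V$ as in (2.4) with $\sigma=-\infty$, and let $L=\frac12|\log\lambda|$. Let $\Omega_z$ be the event on which both of the following hold:

- $\|:\!X^k\!:(t)\|_x\le\lambda^{-k/4}\rho(x)^{k/2}$ for all $|t|\le1$, $x\in M$ and $k\le3$;
- $\lambda v^2\le\lambda^{1/4}$ on $[0,1]\times B(z,L)$.

By Lemmas 3.1 and 3.3, $\mathbb P(\Omega_z^c)\lesssim\lambda+e^L\lambda^{3/4}\lesssim\lambda^{1/4}$.

On $\Omega_z$, step (B) with $r^{-1}=C\rho^{0.52}$ gives $\|U_{-\infty}\|_x\lesssim\lambda^{1/4}\rho^{4/3}$ and $\lambda v^2\lesssim\rho^{1.04}$. Outside $B(z,L)$, the latter is $O(L^{-1/4}\rho^{4/3})$. Hence the whole potential $V$ satisfies (3.3) with $\delta=CL^{-1/4}$.

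We use Proposition 3.4 on $\Omega_z$. On its complement we use (3.5) and the Cauchy–Schwarz inequality. For deterministic $f$, this gives
$$\mathbb E\|\mathbf 1_{C_z}(J(0,t)-e^{-tA})f\|^2\lesssim(L^{-1/2}+\lambda^{1/8})\|\omega_0f\|^2 .$$
Averaging over $z$ proves (b). Both parts hold with $\delta_\lambda=C|\log\lambda|^{-1/4}$. ∎

### 3.3 Proof of Proposition 3.4

Set $\beta(t)=(t-\sigma)^{-0.95}$ and
$$\mathcal E_t(f)=\int\big(|\nabla f|^2+(\beta(t)+\rho^{3/2})f^2\big).$$
By (3.1), the contribution of a ball $B=B(x,1)$ to $\langle U,f^2\rangle$ is at most
$$C\|U\|_x\|f\|_{L^2(B)}^{2-\kappa}\|f\|_{H^1(B)}^\kappa\lesssim\delta\Big(\|f\|_{H^1(B)}^2+(\|U\|_x/\delta)^{2/(2-\kappa)}\|f\|_{L^2(B)}^2\Big).$$
Summing over $x\in\Lambda$, using (3.3) and polarising, we obtain
$$|\langle U(t),fg\rangle|\lesssim\delta\,\mathcal E_t(f)^{1/2}\mathcal E_t(g)^{1/2}.\tag{3.6}$$
In particular, $J_U$ is well defined in the variational sense.

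Let $f=\omega_tJ_U(\sigma,t)F$. Since $|\nabla\log\omega_t|^2\le9\rho\le\frac12\rho^{3/2}+C$,
$$\begin{aligned}\frac12\frac d{dt}\|f\|^2&=-\|\nabla f\|^2+\int\big(|\nabla\log\omega_t|^2-\rho^{3/2}-m_M^2\big)f^2-\langle U,f^2\rangle\\&\le-\frac12\mathcal E_t(f)+C\beta\|f\|^2-\langle U,f^2\rangle .\end{aligned}$$
For small $\bar\delta$, the last term is at most $\frac14\mathcal E_t(f)$ in absolute value. As $\beta$ is integrable, Gronwall's lemma gives
$$\sup_t\|f\|^2+\int_\sigma^T\mathcal E_t(f)\,dt\lesssim\|\omega_\sigma F\|^2 .$$

The function $g=f-\omega_te^{-(t-\sigma)A}F$ vanishes at time $\sigma$. It satisfies the same differential inequality, with $\langle U,fg\rangle$ as the last term. By (3.6) and Young's inequality,
$$\frac d{dt}\|g\|^2\lesssim\beta\|g\|^2+\delta^2\mathcal E_t(f).$$
A second application of Gronwall's lemma completes the proof. ∎

## 4 The measure in infinite volume

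We first express the covariance through the linearised equation. We then prove Theorem 1.1 in Section 4.2 and Theorem 2.6 in Section 4.3. We write $S_R$ for the covariance of $\mu_{M_R}$, and $\mathcal P_t$ for the Markov semigroup of (2.1) with $h=0$.

### 4.1 Response formula

**Lemma 4.1.** *On functions of mean zero in $L^2(\mu_M)$, one has $\|\mathcal P_t\|\le e^{-\nu^2t/2}$. In the stationary case,*
$$S_R=\int_0^\infty\mathbb E\,J(0,t)\,dt .\tag{4.1}$$
*In particular, $\|S_Rf\|_w\lesssim\|f\|_w$ for weights of slope $a_0$. Furthermore,*
$$\operatorname*{ess\,sup}_y\int S_R(y,y')^2dy'\lesssim1 .\tag{4.2}$$

*Proof.* Run two solutions with the same noise from independent initial conditions of law $\mu_M$. Their difference satisfies $D(t)=J(1,t)D(1)$, and $\mathbb E\|D(1)\|^2<\infty$ by (3.2). By (2.5), every Lipschitz cylindrical function $F$ satisfies $\operatorname{Var}(\mathcal P_tF)\le Ce^{-\nu^2t}$, with $C$ depending on $F$, $R$ and $\lambda$. These functions are dense and $\mathcal P_t$ is self-adjoint, so the spectral theorem gives the first claim.

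Let $f,h$ be smooth and let $\tau$ be small. Let $\Phi^\tau$ be the solution with drift $\tau h$ and the same initial condition as $\Phi$. Then
$$\Phi^\tau_t-\Phi_t=\tau\int_0^tJ^\tau(\sigma,t)h\,d\sigma,$$
where $J^\tau$ is the propagator associated with the pair $(\Phi^\tau,\Phi)$. Invariance of $\mu_M^{\tau h}$ gives
$$\mu_M^{\tau h}\big(\phi(f)-\mathcal P_t\phi(f)\big)=\tau\int\mu_M^{\tau h}(d\phi)\,\mathbb E_\phi\int_0^t\langle f,J^\tau(\sigma,t)h\rangle\,d\sigma .$$
The inner integral converges pathwise as $\tau\to0$. By (2.5), it is bounded in $L^2(\mathbb P)$ uniformly in $\phi$. Dividing by $\tau$ and using stationarity, we get
$$\operatorname{Cov}\big(\phi(h),\phi(f)-\mathcal P_t\phi(f)\big)=\int_0^t\mathbb E\langle f,J(0,\sigma)h\rangle\,d\sigma .$$
Letting $t\to\infty$ proves (4.1). Taking $f=h$ gives
$$\mathbb E\big(\Phi_0(h)-\Phi_{-t}(h)\big)^2\lesssim t\|h\|^2 .\tag{4.3}$$

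For (4.2), write $\Phi_0=v(0)+\sum_{n\ge0}X^{(n)}$. Here $X^{(0)}$ is the contribution to $X(0)$ of the noise before time $-1$. For $n\ge1$, $X^{(n)}$ is the contribution of the interval $[-2^{1-n},-2^{-n}]$. Each of these fields has bounded pointwise variance, as does $v(0)$ by Lemma 3.3.

For $n\ge1$, the field $X^{(n)}$ is centred and independent of $\Phi_{-2^{1-n}}$. By (4.3),
$$|\mathbb E\,X^{(n)}(y)\Phi_0(h)|\lesssim2^{-n/2}\|h\| .$$
For the other two terms we use $\mathbb E\,\Phi_0(h)^2\lesssim\|h\|^2$. Summing gives $\|S_Rh\|_{L^\infty}\lesssim\|h\|$, which is (4.2). ∎

### 4.2 Proof of Theorem 1.1

Let $M'$ be any closed surface containing $O=B(o,r)$, and let $M=M_R$ with $R\ge2r+2$. Take stationary solutions $\Phi$ on $M$ and $\Phi'$ on $M'$, driven by noises which agree on $O$. The corresponding solutions of the linear equation differ on $O$ by a solution of the homogeneous heat equation, which is smooth. Thus $\Phi'$ is a solution in $O$ in the sense of Definition 2.3.

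Choose $\vartheta$ equal to $1$ on $B(o,r-5)$. Let $\vartheta_1$ be a smooth cutoff supported in that ball and equal to $1$ on $B(o,r-6)$. Then $D=\Phi-\Phi'$ satisfies
$$(\partial_t+A+V)(\vartheta_1D)=-2\nabla\vartheta_1\cdot\nabla D-(\Delta\vartheta_1)D\qquad\text{on }M.$$
Let $w=e^{-a_0d(\cdot,o)}$. For $t\ge1$, (3.2) shows that the squared weighted norm of the right-hand side has expectation $O(\lambda^{-1}e^{(1-2a_0)r})$. Duhamel's formula from time $1$ and (2.5) give
$$\limsup_{t\to\infty}\mathbb E\|\vartheta_1D(t)\|_w^2\lesssim\lambda^{-1}e^{(1-2a_0)r}.\tag{4.4}$$

The right-hand side of (4.4) vanishes as $r\to\infty$. The finite-dimensional distributions are therefore Cauchy, and their limit does not depend on the sequence of surfaces. All moments converge by (3.2). Since $\|S_R\|\lesssim1$, the Minlos theorem yields the measure $\mu$.

Composing the embeddings with an isometry of $\mathbf H$ produces another approximating sequence, so $\mu$ is invariant. Reflection positivity is proved in Appendix B. ∎

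The same coupling shows that
$$S_R\to S\quad\text{in }L^2_{\rm loc}(\mathbf H\times\mathbf H).\tag{4.5}$$
Indeed, on $B\times B$ for a fixed ball $B$, we have $S_R-S_{R'}=\mathbb E(D\otimes\Phi+\Phi'\otimes D)$. Since the covariance operators are uniformly bounded, the squared $L^2$ norm of this kernel is $O(\mathbb E\|D\|_{L^2(B)}^2)$.

### 4.3 Proof of Theorem 2.6

Fix $a\in(\nu,\nu+1)$ so close to $\nu$ that
$$\tfrac12(1+e^{-\nu^2/2})\,e^{a^2-\nu^2}<1\tag{4.6}$$
and that $\pm\nu$ are the only zeros of $1-e^{\zeta^2-\nu^2}$ in the strip $|\operatorname{Re}\zeta|\le a$. Fix $b\in(\nu,a)$ and let $w=e^{a\,d(\cdot,o)}$. We work in the stationary case.

*(A) Contraction of the fluctuating part.* Let $\mathcal H_w$ be the Hilbert space of $L^2(M)$-valued functions $F(\phi)$, with squared norm $\int\|F(\phi)\|_w^2\,\mu_M(d\phi)$. Let $P$ be the expectation, that is, the orthogonal projection onto deterministic elements, and let $Q=1-P$. Define
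$$(\mathbf T_tF)(\phi)=\mathbb E\big[J(0,t)F(\Phi_0)\,\big|\,\Phi_t=\phi\big],\qquad\mathbf T=\mathbf T_1 .$$
By the Markov property, this is a semigroup. By Theorem 2.4(a), it is bounded on $\mathcal H_w$ for $t\le1$, uniformly in $R$. We claim that there is $c>0$, depending only on $m$, such that
$$\|Q\mathbf T\|_{\mathcal H_w\to\mathcal H_w}\le1-c .\tag{4.7}$$

On the time interval $[0,1]$, write $J=\frac12\tilde J+\frac12(2J-\tilde J)$. By Theorem 2.4(a) and reversibility,
$$\mathbb E[\tilde JF(\Phi_0)\,|\,\Phi_1]=e^{-A}(\mathcal P_1F)(\Phi_1)$$
up to an error of norm at most $\delta_\lambda\|F\|_{\mathcal H_w}$. By Lemma 4.1 and (2.3), the image of this term under $Q$ has norm at most
$$\big(e^{-\nu^2/2}e^{a^2-\nu_R^2}+\delta_\lambda\big)\|F\|_{\mathcal H_w}.$$

The operator $2J-\tilde J=J-(\tilde J-J)$ is a difference of positivity preserving operators whose sum is $\tilde J$. Hence $|(2J-\tilde J)F|\le\tilde J|F|$, and the corresponding term has norm at most
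$$\big(e^{a^2-\nu_R^2}+\delta_\lambda\big)\|F\|_{\mathcal H_w}.$$
Averaging the two bounds and using (4.6) proves (4.7) for large $R$ and small $\lambda$.

*(B) Schur complement.* Given a deterministic $f$, set
$$F=\sum_{j\ge0}(Q\mathbf T)^jf,\qquad k_R=P\mathbf TF,\qquad n_R=\int_0^1P\mathbf T_tF\,dt .$$
Since $F-Q\mathbf TF=f$, we have $(1-\mathbf T)F=f-k_R$. On the unweighted space, the powers of $\mathbf T$ decay exponentially by (2.5). Thus $F=\sum_j\mathbf T^j(f-k_R)$, and (4.1) gives
$$S_R(f-k_R)=n_R .\tag{4.8}$$

By Theorem 2.4(b), $\|Q\mathbf Tf\|_{\mathcal H_w}\le\delta_\lambda\|f\|_w$. By (4.7), it follows that $\|F-f\|_{\mathcal H_w}\lesssim\delta_\lambda\|f\|_w$. Using Theorem 2.4(b) once more,
$$\|k_R-e^{-A}f\|_w+\Big\|n_R-\int_0^1e^{-tA}f\,dt\Big\|_w\lesssim\delta_\lambda\|f\|_w .\tag{4.9}$$

*(C) Passage to $\mathbf H$.* Let $f\in C_c^\infty(\mathbf H,\mathbf C)$ be radial. Along a subsequence, $k_R$ and $n_R$ converge weakly in $L^2_{\rm loc}(\mathbf H)$ to functions $k$ and $n$. By the Feynman–Kac formula, the free semigroups applied to $f$ converge locally. So (4.9) holds for $k$ and $n$, with $A=-\Delta+m^2$ on $\mathbf H$.

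For a test function $h$, the functions $S_Rh$ are bounded in $L^2$, and they converge in $L^2_{\rm loc}$ by (4.5). The $L^2$ norm of $k_R$ outside $B(o,r)$ is $O(e^{-ar})$. Testing (4.8) against $h$ therefore gives $S(f-k)=n$.

Since $S$ commutes with rotations, we may average over them. We thus assume that $k$ and $n$ are radial.

*(D) Meromorphic continuation.* We use standard facts about the spherical transform [Hel84]. Let $\varphi_\zeta$ be the radial solution of $\Delta\varphi_\zeta=(\zeta^2-\frac14)\varphi_\zeta$ with $\varphi_\zeta(o)=1$. At distance $r$ from $o$, it satisfies $|\varphi_\zeta|\lesssim(1+r)e^{(|\operatorname{Re}\zeta|-1/2)r}$. For radial $g$ with $\|g\|_w<\infty$, the transform $\hat g(\zeta)=\int g\varphi_\zeta$ is therefore even and holomorphic on $|\operatorname{Re}\zeta|<a$.

The operator $S$ is bounded, symmetric and commutes with isometries. It thus acts as multiplication by a real even function $\hat S$ on the imaginary axis, where $\hat S(\hat f-\hat k)=\hat n$ almost everywhere. By (4.9), on the whole strip,
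$$\big|\hat k-e^{\zeta^2-\nu^2}\hat f\big|+\Big|\hat n-\frac{1-e^{\zeta^2-\nu^2}}{\nu^2-\zeta^2}\hat f\Big|\lesssim\delta_\lambda\|f\|_w\|\varphi_\zeta\|_{1/w}.\tag{4.10}$$
Whenever $\hat f-\hat k$ is not identically zero, the quotient $\hat n/(\hat f-\hat k)$ is a meromorphic continuation of $\hat S$. All these continuations coincide, so we may choose $f$ depending on the point at which we evaluate $\hat S$.

Let $\mathbb D_\pm$ be the open discs about $\pm\nu$ of radius $\frac12\min(b-\nu,\nu-\frac12)$. Consider a point $\zeta$ outside these discs with $|\operatorname{Re}\zeta|\le b$. There $|1-e^{\zeta^2-\nu^2}|\gtrsim1$. By duality, we can choose $f$ with
$$|\hat f(\zeta)|\ge\tfrac12\|f\|_w\|\varphi_\zeta\|_{1/w}>0 .$$
Then (4.10) shows that the denominator does not vanish at $\zeta$, and that
$$\big|\hat S(\zeta)-(\nu^2-\zeta^2)^{-1}\big|\lesssim\delta_\lambda\tag{4.11}$$
uniformly over all such $\zeta$.

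To treat the discs, fix a single bump $f$ of small support, so that $\hat f$ has no zeros on $\bar{\mathbb D}_+$. By (4.10) and Rouché's theorem, $\hat f-\hat k$ has exactly one zero in $\mathbb D_+$, counted with multiplicity. Hence $\hat S$ has at most one pole there, and any such pole is simple.

Integrate $\hat S$ and $\zeta\hat S$ over $\partial\mathbb D_+$ and use (4.11). This shows that the pole is present, with residue $-\frac1{2\nu}+O(\delta_\lambda)$ and location $\nu_\lambda=\nu+O(\delta_\lambda)$. Both are real, because $\hat S(\bar\zeta)=\overline{\hat S(\zeta)}$. Since $\hat S$ is even, we conclude that
$$\hat S(\zeta)=\frac Z{\nu_\lambda^2-\zeta^2}+\mathcal R(\zeta),\qquad Z=1+O(\delta_\lambda),$$
where $\mathcal R$ is even, holomorphic and uniformly bounded on $|\operatorname{Re}\zeta|\le b$.

*(E) Return to position space.* With $s=\nu_\lambda+\frac12>1$, the first term is the multiplier of $ZG_s$. The radial function $S\chi-ZG_s\chi$ therefore has transform $\hat\chi\mathcal R$, which decays rapidly in the strip. Set
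$$g(t)=\frac1{2\pi}\int e^{ity}(\hat\chi\mathcal R)(iy)\,dy .$$
This function is even, and shifting the contour gives $|g'(t)|\lesssim(t\wedge1)e^{-bt}$ for $t\ge0$. By the Abel inversion formula [Iwa02, Section 1.8], the value of $S\chi-ZG_s\chi$ at distance $r$ from $o$ is
$$-\frac1{\pi\sqrt2}\int_r^\infty\frac{g'(t)\,dt}{\sqrt{\cosh t-\cosh r}}=O\big(e^{-(b+1/2)r}\big).$$
The theorem follows by invariance, with $\eta_0=(b-\nu)/2$. ∎

## Appendix A. Local a priori bound

Bounds of this kind were proved in flat space in [MW20]. To handle the metric, we use the blow-up method of [PQS07]; see [CG25] for scaling arguments in the setting of singular equations.

*Proof of Lemma 3.2.* Write $N=|u|+|\nabla u|^{1/2}$. Suppose that there is a sequence of surfaces, cylinders and solutions along which $rN(t,x)\to\infty$. On the cylinder, set
$$q(t',y)=r-\max\big(\sqrt{t-t'},d(x,y)\big).$$
Let $(t_*,x_*)$ maximise $qN$, and write $q_*=q(t_*,x_*)$ and $\varepsilon=1/N(t_*,x_*)$. Then $q_*/\varepsilon\ge rN(t,x)\to\infty$, so $\varepsilon/r\to0$. On the backward cylinder of radius $q_*/2$ based at $(t_*,x_*)$, we have $q\ge q_*/2$ and hence $N\le2/\varepsilon$.

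In normal coordinates at $x_*$, set $\tilde u(\tau,y)=\varepsilon u(t_*+\varepsilon^2\tau,\varepsilon y)$. Then $|\tilde u|+|\nabla\tilde u|^{1/2}$ equals $1$ at the origin. It is at most $2$ on cylinders which exhaust $(-\infty,0]\times\mathbf R^2$.

The function $\tilde u$ solves an equation of the same form. The rescaled metrics converge smoothly to the Euclidean one. The rescaled $Y_k$ have local norms $O((\varepsilon/r)^{k-\kappa})$, which tend to zero. The right-hand side is thus locally bounded in $L^\infty_\tau\mathcal C^{-\kappa}$, and interior Schauder estimates show that $\tilde u$ and $\nabla\tilde u$ are locally equicontinuous.

Along a subsequence, $\tilde u$ converges together with its gradient to a bounded solution of $\partial_\tau u=\Delta u-u^3$ on $(-\infty,0]\times\mathbf R^2$. Comparison with $\pm(2(\tau-\tau_0))^{-1/2}$, followed by $\tau_0\to-\infty$, shows that this solution vanishes. This contradicts the normalisation at the origin. ∎

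## Appendix B. Correlation inequalities

*Proof of Proposition 2.7.* The bound on $\int S(o,y)^2dy$ follows from (4.2), (4.5) and invariance.

Consider a finite system of real spins with density proportional to
$$\exp\Big(\sum_{x\ne y}K_{xy}\phi_x\phi_y-\sum_x\big(\tfrac14\lambda_x\phi_x^4+q_x\phi_x^2\big)\Big),\qquad K_{xy}\ge0,\quad\lambda_x>0,\quad q_x\in\mathbf R .$$
Rescaling the spins makes $\lambda_x$ constant. The following results therefore apply to it.

- The bound (2.6) consists of the first Griffiths inequality and Newman's Gaussian inequality [New75].
- The bound (2.7) follows from the Griffiths and Lebowitz inequalities [GJ87, Section 4.3].
- The bound (2.8), with each $\lambda\int dy$ replaced by $\sum_y\lambda_y$, consists of the first and second order skeleton inequalities [BFS83].

Write the metric of $M_R$ as $\Omega|dx|^2$ on a flat square torus. The Dirichlet energy is conformally invariant. Relative to the flat free field of unit mass, $\mu_{M_R}$ therefore has density proportional to
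$$\exp\Big(-\int\big(\tfrac\lambda4\Omega:\!\phi^4\!:_0+\,q:\!\phi^2\!:_0\big)\,d^2x\Big).$$
Here $:\ :_0$ denotes flat Wick ordering, and the smooth function $q$ accounts for the mass and for the change of Wick ordering.

The nearest-neighbour lattice approximations of this measure are of the above form. When the lattice fields are realised by Fourier truncation on the probability space of the free field, their densities converge in every $L^p$, $p<\infty$. This is the classical lattice approximation [GRS75, Section IV], whose proof is unchanged on a torus with smooth coefficients and $\Omega>0$.

It follows that all moments converge. The two-point function differs from the free covariance $G$ by a multiple of the image under $G^{1/2}\otimes G^{1/2}$ of the second chaos kernel of the density. It therefore converges in $L^p(M_R\times M_R)$ for all $p<\infty$. Hence (2.6)–(2.8) hold for $\mu_{M_R}$.

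The lattice measures are also reflection positive across the coordinate axis through $o$, since they are symmetric and have nearest-neighbour interactions. This property passes to $\mu_{M_R}$.

Now let $R\to\infty$. Convergence of moments gives (2.6), (2.7) and reflection positivity across one geodesic. By invariance, reflection positivity holds across all of them.

For (2.8), the functions $S_Rf_i$ are uniformly bounded by (4.2), and they converge in $L^2_{\rm loc}$. By Lemma 4.1, their $L^2$ norms outside $B(o,r)$ are $O(e^{-a_0r})$. Together with (4.2), this shows that the region where $y$ or $y'$ lies outside $B(o,r)$ contributes $O(e^{-2a_0r})$ to each integral, uniformly in $R$. On the remaining region the integrals converge by (4.5). ∎
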